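\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathfrak{H}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\av}[1]{\langle #1\rangle}
\begin{document}

\title{All high-frequency limits of the Schr\"odinger flow on the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine all pairs formed by the semiclassical measure of a sequence of initial data and the limit of the Wigner distributions of the corresponding solutions to the Schr\"odinger equation on a flat torus of any dimension. On the standard torus, the high-frequency part of such a pair is an arbitrary superposition of elementary pairs, each given by a wave function living on a closed rational subtorus. Earlier structure theorems gave necessary conditions on the evolved measure; the condition found here is also sufficient, and it includes the initial measure. It holds for continuous potentials and, through the recent lossless Strichartz estimates, for all bounded potentials on the standard torus. We deduce exactly when the initial measure determines the evolved one. We also classify the quantum limits of the standard torus that give no mass to momenta in rational subspaces of dimension at most four.
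\end{abstract}

\section{Introduction}

We study the equation
\begin{equation}
i\partial_t u+\tfrac12\Delta_x u=V(t,x)u,\qquad (t,x)\in\R\times\T, \label{Schrod}
\end{equation}
on a flat torus $\T=\R^d/\Gamma$, where $V$ is real, bounded and measurable. The standard torus corresponds to $\Gamma=2\pi\Z^d$. We write $U_V(t)$ for the propagator from time $0$ to time $t$, $\Gamma^*$ for the lattice of frequencies, and $D=-i\nabla_x$. Our aim is to list all the ways in which the energy of a highly oscillating sequence of solutions can be distributed in phase space, together with the initial distributions that can precede each of them.

The Wigner distribution of $u\in L^2(\T)$ acts on $a\in C_c^\infty(T^*\T)$ by $\langle w_u^h,a\rangle=(\Op_h(a)u|u)$, where
\[
\Op_h\big(e^{iv\cdot x}b(\xi)\big)=e^{iv\cdot x}\,b\big(h(D+v/2)\big),\qquad v\in\Gamma^*.
\]
Fix any sequence $h_n\to0^+$. By a \emph{sequence of data} we mean a bounded sequence $(u_n)$ in $L^2(\T)$ that is $h$-oscillating:
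\[
\lim_{R\to\infty}\limsup_{n\to\infty}\|\mathbf 1_{|h_nD|>R}\,u_n\|=0 .
\]
We call $(\mu_0,\mu)$ a \emph{limit pair} if some sequence of data satisfies
\begin{equation}
\langle w^{h_n}_{u_n},a\rangle\to\int a\,d\mu_0,\qquad
\int\varphi(t)\langle w^{h_n}_{U_V(t)u_n},a\rangle\,dt\to\int\varphi(t)\int a\,d\mu(t)\,dt
\label{conv}
\end{equation}
for all $a\in C_c^\infty(T^*\T)$ and $\varphi\in L^1(\R)$.\smallskip

\noindent\emph{Structure of the limits.} Maci\`a \cite{M} treated the standard torus with $V=0$. He showed that $\mu_0$ does not determine $\mu$ in general. His main theorem writes $\mu(t)$ as the $x$-average of $\mu_0$ plus a series of signed measures, one for each rational direction, governed by density matrices on closed geodesics. Anantharaman and Maci\`a \cite{AM} replaced this series by a sum of positive terms indexed by sublattices, and allowed potentials whose discontinuities form a null set. With Fermanian-Kammerer \cite{AFM} they extended the analysis to integrable Hamiltonians. Regularity of the position densities is studied in \cite{AJM,Burq}.

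These theorems give necessary conditions on $\mu$. To our knowledge it was not known which measures actually occur, nor which $\mu$ can follow a given $\mu_0$. We answer both questions.\smallskip

\noindent\emph{The potential.} Consider the following property of $\T$: for some $p>2$ and every bounded interval $J$,
\begin{equation}
\|e^{it\Delta/2}u\|_{L^p(J\times\T)}\le C_J\|u\|_{L^2(\T)}. \label{S}
\end{equation}
For $d=1$ this is due to Zygmund \cite{Zyg}; see \cite{DFGGL} for the sharp range. For $d=2$ it was suggested in \cite{M}. On the standard torus it is now known in every dimension, by very recent work of Yang; see \cite{Y,Wei}, and \cite{Dec} for other flat tori. \emph{Throughout, we assume that $V$ is continuous or that (\ref{S}) holds.} On the standard torus every bounded potential is therefore allowed. For continuous $V$, and in particular for $V=0$, none of these estimates is used.\smallskip

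\noindent\emph{Elementary pairs.} The letter $\Lambda$ always denotes a primitive sublattice of $\Gamma^*$. This means that $\Lambda=\Gamma^*\cap E_\Lambda$, where $E_\Lambda$ is the linear span of $\Lambda$. Put
\[
I_\Lambda=E_\Lambda^\perp,\qquad G_\Lambda=E_\Lambda/(E_\Lambda\cap\Gamma).
\]
The group $G_\Lambda$ injects into $\T$. On the standard torus it is a closed subtorus, and it is a closed geodesic when $\Lambda$ has rank one. The image of $I_\Lambda$ in $\T$ is always a closed subtorus. We write $\av{\cdot}_\Lambda$ for the average of a function or measure over translations by it; this average keeps the Fourier modes that lie in $\Lambda$.

An \emph{elementary datum} is a quadruple $e=(\Lambda,z,\xi,\phi)$, where $\Lambda\ne\Gamma^*$, $z\in\T$, $\xi\in I_\Lambda$, and $\phi$ is a unit vector of $L^2(G_\Lambda)$. Let $\phi(t)$ solve
\[
i\partial_t\phi+\tfrac12\Delta_y\phi=\av{V}_\Lambda(t,z+y)\,\phi\quad\text{on }G_\Lambda,\qquad\phi(0)=\phi .
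\]
Define probability measures on $T^*\T$ by
\[
\int a\,d\mu_0^e=\int_{G_\Lambda}a(z+y,\xi)|\phi(y)|^2dy,\qquad
\int a\,d\mu^e(t)=\int_{G_\Lambda}\av{a}_\Lambda(z+y,\xi)|\phi(t,y)|^2dy .
\]
Thus $e$ describes a particle that is quantum along $z+G_\Lambda$, and classical, with momentum $\xi$, in the orthogonal directions.

\begin{theorem}\label{ThmMain}
Let $\T$ be the standard torus of any dimension. Then $(\mu_0,\mu)$ is a limit pair if and only if there exist $u\in L^2(\T)$ and a finite positive Borel measure $M$ on the set of elementary data such that, for a.e.\ $t$,
\begin{equation}
\mu_0=|u|^2dx\otimes\delta_0+\int\mu_0^e\,dM(e),\qquad
\mu(t)=|U_V(t)u|^2dx\otimes\delta_0+\int\mu^e(t)\,dM(e).
\label{MainFormula}
\end{equation}
\end{theorem}

The function $u$ is the weak limit of the data. For $V=0$, grouping the nonzero Fourier modes of $\mu(t)$ by the line they span gives back the series of \cite{M}. Theorem \ref{ThmComplete} extends the classification to every flat torus. It also shows that the parameters depend on the data alone, and not on $V$.

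As a consequence, the question of when $\mu_0$ determines $\mu$ has a purely geometric answer.

\begin{corollary}\label{CorUnique}
Let $\T$ be any flat torus and $\mu_0$ a finite positive measure on $T^*\T$. There is always a limit pair $(\mu_0,\mu)$ with $\mu(t)=\av{\mu_0}_{\{0\}}$, the $x$-average of $\mu_0$. It is the only limit pair starting from $\mu_0$ if and only if the following holds. For every $v\in\Gamma^*\setminus\{0\}$, the restriction of $\mu_0$ to $\{\xi\cdot v=0\}$ is carried by a Borel set that meets every line $s\mapsto(x+sv,\xi)$ in a null set.
\end{corollary}

This contains the two cases of equidistribution found in \cite{M}, namely non-resonant measures and point masses. It also shows, for instance, that data concentrating on a round sphere in $\T$ equidistribute whatever their momenta.

In Section \ref{SecEx} we apply Theorem \ref{ThmMain} to eigenfunctions, whose limits were analysed for $d=2$ by Jakobson \cite{Jak}. There our classification is only partial: it leaves out momenta lying in rational subspaces of dimension at most four.

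Several ideas below are borrowed. The splitting by sublattices and the averaged potential come from \cite{AM}, although we obtain the splitting without iterated microlocalization. Keeping track of the position along a resonant set goes back to two-microlocal measures \cite{FK}. The use of (\ref{S}) to reach rough potentials follows \cite{BBZ,BZ}. Our resonant waves are Mackey's systems of imprimitivity, and Lemma \ref{LemSuper} is a form of Fell's absorption principle.

\section{Resonant waves}

\subsection{Preliminaries and definition}

A \emph{wave of type $\Lambda$} is a vector $\psi$ in a Hilbert space $H$ that carries a spectral measure $\pi$ on $\T\times I_\Lambda$ and a strongly continuous unitary representation $T_y=e^{iy\cdot P}$ of $G_\Lambda$, such that
\begin{equation}
T_y\,\pi(a)\,T_y^*=\pi\big(a(\cdot+y,\cdot)\big). \label{cov}
\end{equation}
Here $\pi(a)=\int a\,d\pi$, and the joint spectrum of $P$ lies in $E_\Lambda$. The \emph{measure} and the \emph{correlation} of the wave are
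\[
m_\psi=(\pi(\cdot)\psi|\psi),\qquad c_\psi(a,y)=(\pi(a)T_y\psi|\psi).
\]
The closed span of the vectors $\pi(a)T_y\psi$ is separable and invariant, and we may replace $H$ by it. By (\ref{cov}), the correlation determines all inner products of these vectors. Two waves with the same correlation are thus unitarily equivalent, and we identify them.

An elementary datum defines a wave. Take $H=L^2(G_\Lambda)$ and $\psi=\phi$, let $T_y$ be translation by $y$, and let $\pi(a)$ be multiplication by $a(z+\cdot,\xi)$. Direct sums and direct integrals of waves are waves, and their correlations add.

A \emph{resonant family} consists of one wave $\psi_\Lambda$ of each type, subject to two conditions. First, $\sum_\Lambda\|\psi_\Lambda\|^2<\infty$. Second, $\psi_{\Gamma^*}$ is a single function $u\in L^2(\T)$, with the usual translations and with $\pi(a)$ multiplication by $a(x,0)$.

For $g\in L^1(E_\Lambda)$ we extend the resonant Wigner distribution of \cite{M} by setting
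\[
\mathcal R_u^h(\Lambda;a,g)=\int_{E_\Lambda}g(y)\big(\Op_h(a)\,e^{iy\cdot D}u\,\big|\,u\big)\,dy .
\]
The space $E_{\{0\}}$ carries the unit mass, so $\Lambda=\{0\}$ gives $w_u^h$. A resonant family is the \emph{resonant limit} of $(u_n)$ if, for all $\Lambda$, $a\in C_c^\infty(T^*\T)$ and $g$,
\begin{equation}
\lim_n\mathcal R^{h_n}_{u_n}(\Lambda;a,g)=\sum_{\Lambda'\supset\Lambda}\int_{E_\Lambda}g(y)\,c_{\psi_{\Lambda'}}(a,y)\,dy. \label{reslim}
\end{equation}
By descending induction on the rank of $\Lambda$, the right-hand sides determine every $c_{\psi_\Lambda}$. A resonant limit is therefore unique.

\subsection{Boundedness and convergence}

Fix a free ultrafilter $\mathcal U$ on $\mathbb N$. Consider the Hilbert space of bounded sequences in $L^2(\T)$, with inner product $\lim_{\mathcal U}(f_n|f_n')$, modulo null vectors. A bounded sequence of operators $A_n$ acts on it as an operator $[A_n]$, of norm at most $\limsup\|A_n\|$. Let $\HH$ be the closure of the union over $R$ of the ranges of $[\mathbf 1_{|h_nD|\le R}]$. It contains the class $[u_n]$ of every sequence of data, and it is invariant under Fourier multipliers and under the $e^{iv\cdot x}$.

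For $m\in C(\T)$ and $b\in C_0(\R^d)$, the operators $[m(x)]$ and $[b(h_nD)]$ commute. They define a spectral measure $\pi$ on $T^*\T$, acting in $\HH$. Expanding in Fourier series gives $\pi(a)=[\Op_{h_n}(a)]$ for $a\in C_c^\infty$. The unitaries $T_y=[e^{iy\cdot D}]$ satisfy (\ref{cov}), but they are not continuous in $y$. Let $D_\Lambda$ denote the orthogonal projection of $D$ on $E_\Lambda$.

\begin{proposition}\label{PropDec}
There is an orthogonal decomposition $\HH=\bigoplus_\Lambda\HH_\Lambda$, invariant under $\pi$ and under Fourier multipliers, such that every vector of $\HH_\Lambda$ is a wave of type $\Lambda$. On $\HH_\Lambda$,
\begin{equation}
[f(D_\Lambda)]=f(P)\quad\text{for }f\in C_b(E_\Lambda),\qquad
[f(D_{\Lambda'})]=0\quad\text{for }f\in C_0(E_{\Lambda'}),\ \Lambda'\not\subset\Lambda .
\label{calc}
\end{equation}
The components of the class of a sequence of data form a resonant family, and (\ref{reslim}) holds along $\mathcal U$.
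\end{proposition}

\begin{proof}
Put $Q_{\Lambda,R}=[\mathbf 1_{|D_\Lambda|\le R}]$, and let $Q_\Lambda$ be its strong limit as $R\to\infty$. These projections commute with each other and with Fourier multipliers. Multiplication by $e^{\pm iv\cdot x}$ maps the range of $Q_{\Lambda,R}$ into that of $Q_{\Lambda,R+|v|}$, so $Q_\Lambda$ commutes with $\pi$. Set $\Lambda\vee\Lambda'=\Gamma^*\cap(E_\Lambda+E_{\Lambda'})$. Since $|D_\Lambda|+|D_{\Lambda'}|$ is comparable to $|D_{\Lambda\vee\Lambda'}|$, we have $Q_\Lambda Q_{\Lambda'}=Q_{\Lambda\vee\Lambda'}$. Define
\[
\HH_\Lambda=\operatorname{Ran}Q_\Lambda\cap\bigcap_{\Lambda'\not\subset\Lambda}\ker Q_{\Lambda'} .
\]
These spaces are mutually orthogonal. To see that they span $\HH$, let $\phi\ne0$ and choose $\Lambda$ of maximal rank with $Q_\Lambda\phi\ne0$; this is possible because $Q_{\{0\}}=1$. If $\Lambda'\not\subset\Lambda$, then $\Lambda\vee\Lambda'$ has larger rank, so $Q_{\Lambda'}Q_\Lambda\phi=0$. Hence $Q_\Lambda\phi\in\HH_\Lambda$, and this vector is not orthogonal to $\phi$.

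On the range of $Q_{\Lambda,R}$, the group $(T_y)_{y\in E_\Lambda}$ has the bounded generator $[D_\Lambda\mathbf 1_{|D_\Lambda|\le R}]$. Polynomial approximation gives the first identity of (\ref{calc}) there. That identity and the strong continuity of $T_y$ extend to $\HH_\Lambda$ by density. Also $T_y=1$ for $y\in\Gamma$. The second identity holds because $\|f(D_{\Lambda'})\mathbf 1_{|D_{\Lambda'}|>R}\|\to0$ as $R\to\infty$.

If $b\in C_c(\R^d\setminus I_\Lambda)$, then $b(h_nD)\mathbf 1_{|D_\Lambda|\le R}=0$ for large $n$. So on $\HH_\Lambda$ the measure $\pi$ is carried by $\T\times I_\Lambda$. The operator $\mathbf 1_{|D|\le R}$ has finite rank. Hence $\HH_{\Gamma^*}$ is the space of constant sequences, which is $L^2(\T)$, and the corresponding component of $[u_n]$ is the weak limit of $u_n$ along $\mathcal U$. Finally, $\int_{E_\Lambda}g(y)e^{iy\cdot D}dy$ is a $C_0$ function of $D_\Lambda$, so (\ref{reslim}) follows from (\ref{calc}).
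\end{proof}

\subsection{Additional properties}

Let $E$ be a subspace of $\R^d$. A Borel set $N\subset T^*\T$ is \emph{$E$-negligible} if, for every $(x,\xi)$, the set $\{y\in E:(x+y,\xi)\in N\}$ is null in $E$.

\begin{lemma}\label{LemAC}
(a) For a wave of type $\Lambda$, $\pi(N)=0$ whenever $N$ is $E$-negligible for some $E\subset E_\Lambda$.

(b) A finite positive measure on $\T\times I_\Lambda$ that vanishes on all $E_\Lambda$-negligible sets is the measure of a wave of type $\Lambda$.
\end{lemma}

\begin{proof}
(a) For $\phi\in H$, (\ref{cov}) gives $\|\pi(N)T_y\phi\|^2=\int\mathbf 1_N(x-y,\xi)\,dm_\phi$. This is a continuous nonnegative function of $y$ whose integral over $E$ is zero. So it vanishes at $y=0$.

(b) Let $m$ be the measure and $\tau_y$ the translation by $y$. Put $\nu=\int_{E_\Lambda}e^{-|y|}(\tau_y)_*m\,dy$. If $\nu(N)=0$, then the $E_\Lambda$-orbit of $m$-almost every point meets $N$ in a null set. The points of $N$ with this property form an $E_\Lambda$-negligible set, so $m(N)=0$. Thus $m\ll\nu$.

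On $H=L^2(\nu)$, let $\pi(a)$ be multiplication by $a$, and put
\[
T_yf=(f\circ\tau_y)\,\big(d(\tau_{-y})_*\nu/d\nu\big)^{1/2}.
\]
The density lies between $e^{-|y|}$ and $e^{|y|}$. Hence this unitary representation of $G_\Lambda$ is continuous on $C_c$, and so on $H$. Take $\psi=(dm/d\nu)^{1/2}$.
\end{proof}

If $B\subset\T$ is a null set invariant under $I_\Lambda$, then $B\times\R^d$ is $E_\Lambda$-negligible. By (a), the operator $\pi(\av{V(t)}_\Lambda)$ is therefore well defined for a.e.\ $t$, even when $V$ is only measurable. We let a wave of type $\Lambda$ evolve by
\begin{equation}
i\partial_t\psi(t)=\big(\tfrac12|P|^2+\pi(\av{V(t)}_\Lambda)\big)\psi(t),\qquad\psi(0)=\psi, \label{wave}
\end{equation}
understood in Duhamel form.

\begin{lemma}\label{LemSuper}
Let $\psi$ be a wave of type $\Lambda\ne\Gamma^*$, and let $\chi$ be a unit vector of $L^2(G_\Lambda)$. There is a positive measure $M$ of mass $\|\psi\|^2$ on elementary data of type $\Lambda$ such that
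\[
(\chi(\cdot+y)|\chi)\,c_\psi(a,y)=\int c_e(a,y)\,dM(e),
\]
where $c_e$ is the correlation of the wave defined by $e$.
\end{lemma}

\begin{proof}
By the spectral theorem we may take $H=L^2(Z,\nu)$, where $Z$ is a countable disjoint union of copies of $\T\times I_\Lambda$ and $\pi(a)$ is multiplication by $a$. The function $y'\mapsto\chi(y')T_{y'}\psi$ defines an element of $L^2(G_\Lambda\times Z)$. Let $\phi_\zeta\in L^2(G_\Lambda)$ be its section at a point $\zeta\in Z$ lying over $(z,\xi)$. Fubini's theorem gives
\[
\int_Z\big(a(z+\cdot,\xi)\phi_\zeta(\cdot+y)\big|\phi_\zeta\big)d\nu
=\int_{G_\Lambda}\chi(y'+y)\overline{\chi(y')}\,\big(\pi(a(\cdot+y',\cdot))T_{y'+y}\psi\big|T_{y'}\psi\big)dy' .
\]
By (\ref{cov}), the last inner product equals $c_\psi(a,y)$. Take for $M$ the image of $\|\phi_\zeta\|^2d\nu$ under $\zeta\mapsto(\Lambda,z,\xi,\phi_\zeta/\|\phi_\zeta\|)$.
\end{proof}

\section{Resonant waves and the Schr\"odinger flow}

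Here is the complete form of Theorem \ref{ThmMain}.

\begin{theorem}\label{ThmComplete}
Let $\T$ be any flat torus.
\begin{enumerate}
\item[(i)] Every sequence of data has a subsequence with a resonant limit.
\item[(ii)] Every resonant family is the resonant limit of some sequence of data.
\item[(iii)] If a sequence of data has resonant limit $(\psi_\Lambda)$, then for every potential satisfying our standing assumption, (\ref{conv}) holds with
\begin{equation}
\mu_0=\sum_\Lambda m_{\psi_\Lambda},\qquad
\mu(t)=\sum_\Lambda\av{m_{\psi_\Lambda(t)}}_\Lambda, \label{Formula2}
\end{equation}
where $\psi_\Lambda(t)$ solves (\ref{wave}).
\end{enumerate}
In particular, the limit pairs are exactly the pairs (\ref{Formula2}).
\end{theorem}

The proof uses two lemmas. The first identifies the action of time averages on each $\HH_\Lambda$. Write $S(t)=e^{it\Delta/2}$ and $S_\Lambda(t)=e^{-it|P|^2/2}$.

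\begin{lemma}\label{LemAv}
Let $J$ be a bounded interval. Let $a(t)$ be either $V(t)$, or $\varphi(t)$ times a symbol in $C_c^\infty(T^*\T)$, with $\varphi\in L^1(J)$. Then, on $\HH_\Lambda$,
\begin{equation}
\Big[\int_JS(-t)\Op_{h_n}(a(t))S(t)\,dt\Big]
=\int_JS_\Lambda(-t)\,\pi(\av{a(t)}_\Lambda)\,S_\Lambda(t)\,dt. \label{avg}
\end{equation}
\end{lemma}

\begin{proof}
Suppose first that $a=\varphi(t)e^{iv\cdot x}b(\xi)$, with $b\in C_c^\infty$ or $b=1$. The operator in brackets is
\[
e^{iv\cdot x}\,b\big(h_n(D+v/2)\big)\,F(v\cdot D),\qquad
F(\lambda)=\int_J\varphi(t)e^{it(\lambda+|v|^2/2)}dt ,
\]
and $F\in C_0(\R)$. If $v\notin\Lambda$, its class vanishes on $\HH_\Lambda$, by (\ref{calc}) with $\Lambda'=\Gamma^*\cap\R v$. In that case $\av{a}_\Lambda=0$ too. If $v\in\Lambda$, its class is $\pi(e^{iv\cdot x}b)F(v\cdot P)$. This is the right-hand side of (\ref{avg}), because (\ref{cov}) gives
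\[
f(P)\,\pi(e^{iv\cdot x}b)=\pi(e^{iv\cdot x}b)\,f(P+v).
\]
Norm approximation now covers smooth symbols and continuous potentials.

Assume next that (\ref{S}) holds and that $V$ is merely bounded. Put $r=p/(p-2)$. Choose uniformly bounded continuous $V_m$ with $V_m\to V$ in $L^r(J\times\T)$. By H\"older's inequality and (\ref{S}),
\[
\Big\|\int_JS(-t)(V-V_m)(t)S(t)\,dt\Big\|\le C_J^2\,\|V-V_m\|_{L^r(J\times\T)} .
\]
So the left-hand sides of (\ref{avg}) converge in norm. Along a subsequence, $\av{V_m}_\Lambda\to\av V_\Lambda$ almost everywhere. By Lemma \ref{LemAC}(a), $\pi(\av{V_m(t)}_\Lambda)\to\pi(\av{V(t)}_\Lambda)$ strongly for a.e.\ $t$. The right-hand sides then converge strongly, by dominated convergence.
\end{proof}

The second lemma realizes finite sums of elementary waves.

\begin{lemma}\label{LemPacket}
Let $u\in L^2(\T)$. For finitely many indices $j$, let $\Lambda_j\ne\Gamma^*$, $z_j\in\T$, $\xi_j\in I_{\Lambda_j}$ and $\phi_j\in C_c^\infty(G_{\Lambda_j})$. There is a sequence of data whose resonant limit consists of $u$ and, for each $\Lambda\ne\Gamma^*$, the direct sum of the waves $(\Lambda_j,z_j,\xi_j,\phi_j)$ with $\Lambda_j=\Lambda$. Moreover $\|u_n\|^2\to\|u\|^2+\sum_j\|\phi_j\|^2$.
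\end{lemma}

\begin{proof}
Consider first one index, and drop it from the notation. Let $\kappa=\dim I_\Lambda\ge1$, take $\beta\in C_c^\infty(I_\Lambda)$ of norm one in $L^2$, and set
\[
\beta_n(s)=h_n^{-\kappa/4}\,\beta(s/\sqrt{h_n})\,e^{i\xi\cdot s/h_n}.
\]
The map $(y,s)\mapsto z+y+s$ is a local isometry from $G_\Lambda\times I_\Lambda$ to $\T$, and it is injective on $G_\Lambda\times\{0\}$. It is therefore injective near any compact subset of $G_\Lambda\times\{0\}$. For $\phi\in C_c^\infty(G_\Lambda)$, let $\mathcal J_n\phi$ be the push-forward of $\phi(y)\beta_n(s)$ under this map. Then $\|\mathcal J_n\phi\|=\|\phi\|$ for large $n$, and $\mathcal J_n$ commutes with translations along $E_\Lambda$. Moreover, for smooth $m$,
\[
\|(h_nD-\xi)\mathcal J_n\phi\|=O(h_n^{1/2}),\qquad
\|m\,\mathcal J_n\phi-\mathcal J_n(m(z+\cdot)\phi)\|\to0 .
\]
So, for any $\mathcal U$, the map $\phi\mapsto[\mathcal J_n\phi]$ extends to an isometry $\mathcal J:L^2(G_\Lambda)\to\HH$ that intertwines $\pi$ and the $T_y$, $y\in E_\Lambda$.

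We claim that the range of $\mathcal J$ lies in $\HH_\Lambda$. Since $D_\Lambda\mathcal J_n\phi$ is bounded, that range lies in $\operatorname{Ran}Q_\Lambda=\bigoplus_{\Lambda'\supset\Lambda}\HH_{\Lambda'}$. It also lies in the range of $\pi(N)$, where $N=(z+G_\Lambda)\times\{\xi\}$. If $\Lambda'\supsetneq\Lambda$, choose $v\in\Lambda'\setminus\Lambda$. Each line parallel to $v$ meets $N$ in a countable set, so $\pi(N)=0$ on $\HH_{\Lambda'}$ by Lemma \ref{LemAC}(a). The claim follows.

Now consider all indices. Translating the $\phi_j$, we may assume that $z_j=z_{j'}$ whenever $\Lambda_j=\Lambda_{j'}$ and $z_j+G_{\Lambda_j}=z_{j'}+G_{\Lambda_j}$. Choose the profiles $\beta^j$ of each type to be orthonormal. Then the ranges of the $\mathcal J^j$ are mutually orthogonal. For different types, this follows from the claim. For equal types, either the sets $N_j$ and $N_{j'}$ are disjoint, or $(z_j,\xi_j)=(z_{j'},\xi_{j'})$ and we use $\beta^j\perp\beta^{j'}$.

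Put $u_n=u+\sum_j\mathcal J_n^j\phi_j$. For every $\mathcal U$, the components of $[u_n]$ are the prescribed waves. By Proposition \ref{PropDec}, the required limits hold along every free ultrafilter, and hence in the ordinary sense.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmComplete}]
(i) The quantities $\mathcal R_{u_n}^{h_n}(\Lambda;a,g)$ are bounded, uniformly in $n$, by $\|g\|_{L^1}$ times a seminorm of $a$. By a diagonal argument they all converge along some subsequence. Proposition \ref{PropDec}, applied to that subsequence, identifies the limits.

(iii) The formula for $\mu_0$ is (\ref{reslim}) with $\Lambda=\{0\}$. For $\mu$, it is enough to take $\varphi$ compactly supported and to compute the limit along an arbitrary $\mathcal U$. By uniqueness of the resonant limit, the components of $[u_n]$ are the waves $\psi_\Lambda$.

The operator $W(t)=S(-t)U_V(t)$ solves $i\partial_tW=KW$, where $K(t)=S(-t)V(t)S(t)$. Put $L_n(t)=\varphi(t)S(-t)\Op_{h_n}(a)S(t)$. The quantity to be computed is $\lim_{\mathcal U}(A_nu_n|u_n)$, with
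\[
A_n=\int W(t)^*L_n(t)W(t)\,dt .
\]
On $\HH_\Lambda$, define $K_\Lambda$, $L_\Lambda$, $W_\Lambda$ and $A_\Lambda$ in the same way, from $S_\Lambda$, $\pi(\av V_\Lambda)$ and $\pi(\av a_\Lambda)$. By Lemma \ref{LemProd} in the Appendix, $A_n$ is approximated in norm, uniformly in $n$, by polynomials in the operators $\int_JK$ and $\int_JL_n$. The same polynomials in $\int_JK_\Lambda$ and $\int_JL_\Lambda$ approximate $A_\Lambda$. Lemma \ref{LemAv} then shows that $[A_n]$ preserves $\HH_\Lambda$ and equals $A_\Lambda$ there. Since $\psi_\Lambda(t)=S_\Lambda(t)W_\Lambda(t)\psi_\Lambda$, we get
\[
\lim_{\mathcal U}(A_nu_n|u_n)=\sum_\Lambda\int\varphi(t)\big(\pi(\av a_\Lambda)\psi_\Lambda(t)\big|\psi_\Lambda(t)\big)dt ,
\]
which is (\ref{Formula2}).

(ii) Fix a resonant family and a countable dense list of tests $(\Lambda;a,g)$. Consider the total mass $\sum\|\psi_\Lambda\|^2$ and the right-hand sides of (\ref{reslim}) for the first $m$ tests. We approximate these numbers within $1/m$ by those of a family as in Lemma \ref{LemPacket}, keeping $u=\psi_{\Gamma^*}$ fixed.

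First discard all but finitely many waves. Each $G_\Lambda$ is the product of a torus and a vector space, so it has unit vectors $\chi_R$ with $(\chi_R(\cdot+y)|\chi_R)\to1$ for every $y$. By Lemma \ref{LemSuper} and dominated convergence, each remaining wave of type $\Lambda\ne\Gamma^*$ can be replaced, with a small error, by an integral of elementary waves. Only finitely many bounded functions of $e$ are being integrated, so this integral can be replaced by a finite sum with positive weights. Finally, absorb the weights into the functions $\phi$ and approximate these in $C_c^\infty(G_\Lambda)$.

Lemma \ref{LemPacket} now gives sequences $(u_n^m)_n$. Choose $n_1<n_2<\cdots$ so that, for $n\ge n_m$, the squared norm of $u_n^m$ and its first $m$ tests are within $2/m$ of their targets. Put $u_n=u_n^m$ for $n_m\le n<n_{m+1}$. This sequence is bounded, and it satisfies (\ref{reslim}) for all tests by density. With $\mu_0=\sum m_{\psi_\Lambda}$, we have
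\[
\|u_n\|^2-(b(h_nD)u_n|u_n)\to\int(1-b)\,d\mu_0\qquad\text{for }b\in C_c^\infty(\R^d).
\]
Taking $0\le b\le1$ equal to one on a large ball shows that $(u_n)$ is $h$-oscillating.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmMain}]
On the standard torus each $G_\Lambda$ is compact, so Lemma \ref{LemSuper} applies with $\chi$ constant. It shows that every wave of type $\Lambda\ne\Gamma^*$ is the direct integral of elementary waves against a finite measure. Conversely, every $(u,M)$ defines a resonant family by direct integration. Equation (\ref{wave}) acts fibrewise on a direct integral, so (\ref{Formula2}) becomes (\ref{MainFormula}).
\end{proof}

\section{Additional properties and examples}\label{SecEx}

Formula (\ref{Formula2}) gives a representative of $\mu(t)$ that is continuous in $t$ for the total variation norm. Its value at $t=0$ need not be $\mu_0$, and the possible jumps can be described without any Hilbert space.

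\begin{proposition}\label{PropJump}
Given $\mu_0$, the possible values of $\mu(0)$ are exactly the sums $\sum_\Lambda\av{m_\Lambda}_\Lambda$. Here $\mu_0=\sum_\Lambda m_\Lambda$ is any decomposition into positive measures such that each $m_\Lambda$ is carried by $\T\times I_\Lambda$ and vanishes on $E_\Lambda$-negligible sets.
\end{proposition}

\begin{proof}
Combine Theorem \ref{ThmComplete} with Lemma \ref{LemAC}. For $\Lambda=\Gamma^*$, the condition says exactly that $m_\Lambda=|u|^2dx\otimes\delta_0$ for some $u\in L^2(\T)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorUnique}]
Any $\mu_0$ is the measure of a wave of type $\{0\}$. For that type, (\ref{wave}) only changes a phase, so $\mu(t)=\av{\mu_0}_{\{0\}}$.

Suppose the condition holds, and consider any resonant family with initial measure $\mu_0$. Let $\Lambda\ne\{0\}$ and $v\in\Lambda\setminus\{0\}$. The measure $m_{\psi_\Lambda}$ is dominated by the restriction of $\mu_0$ to $\{\xi\cdot v=0\}$, so it is carried by an $\R v$-negligible set. By Lemma \ref{LemAC}(a), $\psi_\Lambda=0$. Only the type $\{0\}$ remains.

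Suppose now that the condition fails for $v$, and call the restriction $\mu_0^v$. Negligible sets are stable under countable unions, so there is an $\R v$-negligible set $N$ maximizing $\mu_0^v(N)$. The restriction of $\mu_0^v$ to the complement of $N$ is nonzero and vanishes on all $\R v$-negligible sets. For a suitable $\theta$, its further restriction $m$ to $\{\cos(v\cdot x-\theta)>1/2\}$ is still nonzero. Apply Proposition \ref{PropJump} with $m_{\Gamma^*\cap\R v}=m$ and $m_{\{0\}}=\mu_0-m$. We get a limit pair with $\int\cos(v\cdot x-\theta)\,d\mu(0)>0$. By continuity, $\mu(t)\ne\av{\mu_0}_{\{0\}}$ for small $t$.
\end{proof}

The evolved measure also constrains the initial one, in the directions along which it has been averaged. For example, take $V=0$ on the standard two-dimensional torus, let $e_1,e_2$ be the canonical basis, and let
\[
\mu(t)=(2\pi)^{-2}\big(1+\cos(x_1-t/2)\big)dx\otimes\delta_{e_2}.
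\]
Then $(\mu_0,\mu)$ is a limit pair exactly when $\mu_0$ is a product
\[
\mu_0=(2\pi)^{-1}(1+\cos x_1)\,dx_1\otimes\sigma(dx_2)\otimes\delta_{e_2},
\]
with $\sigma$ a probability measure. Indeed, in (\ref{MainFormula}) we must have $u=0$, and $M$ must be a probability measure on data with $\xi=e_2$ and $\Lambda\in\{\{0\},\Z e_1\}$. For the second type write $\phi(y)=(2\pi)^{-1/2}\sum c_ke^{ik(z_1+y)}$. Comparing the coefficients of $e^{i(x_1-t/2)}$ gives $\int c_1\overline{c_0}\,dM=1/2$, the first type contributing nothing. Since $\sum|c_k|^2=1$, almost every datum is of the second type, with $c_0=c_1$ and all other $c_k$ zero. Only the law $\sigma$ of $z_2$ is free.\smallskip

We end with eigenfunctions of the Laplacian on the standard torus. A \emph{quantum limit} is a limit of $w^{h_n}_{u_n}$, where $-\Delta u_n=\lambda_nu_n$, $\|u_n\|=1$ and $h_n=\lambda_n^{-1/2}\to0$.

A \emph{block} is a triple $(\Lambda,\xi,f)$, where $\xi\in I_\Lambda$ is a unit vector and $f$ is a normalized eigenfunction whose frequencies lie in one coset of $\Lambda$. Let $k$ be one of these frequencies, and put $L=\Z^d\cap I_\Lambda$. The \emph{residue set} of the block is the closure of $\{|k+w|^2:w\in L\}$ in $\widehat\Z=\prod_\ell\Z_\ell$, the product running over primes. It does not depend on the choice of $k$.

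\begin{proposition}\label{PropQL}
Every quantum limit has the form
\begin{equation}
\int|f|^2dx\otimes\delta_\xi\;dM(\Lambda,\xi,f), \label{QL}
\end{equation}
where $M$ is a probability measure carried by blocks whose residue sets contain a common point $\bar\lambda$. Conversely, every such measure with $\dim I_\Lambda\ge5$ for $M$-almost every block is a quantum limit.

In particular, among the measures that give no mass to $\T\times W$ for any rational subspace $W$ of dimension at most four, the quantum limits are exactly the measures (\ref{QL}).
\end{proposition}

We use the following approximation theorem; see \cite{Sar} for a quantitative version. Fix a positive definite integral quadratic form $F$ in at least five variables, a residue class of vectors modulo an integer, and a nonempty open subset of the real ellipsoid $F=1$. Let $N$ be a sufficiently large integer such that $F(x)=N$ is solvable in that class over every $\Z_\ell$. Then it has an integer solution in that class with $x/\sqrt N$ in the open set.

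\begin{proof}
After extraction, $\lambda_n\to\bar\lambda$ in $\widehat\Z$ and $(u_n)$ has a resonant limit. Take $V=0$. Then $\mu(t)=\mu_0$ is carried by $\{|\xi|=1\}$, so $u=0$ in (\ref{MainFormula}). The characters of $G_\Lambda$ are the $e^{i\eta\cdot y}$, with $\eta$ in the projection of $\Z^d$ on $E_\Lambda$. Call $\eta$ \emph{active} if $\psi_\Lambda$ has a nonzero component in $\ker(P-\eta)$. In that case, by (\ref{calc}), infinitely many $u_n$ have a frequency $k_n$ projecting to $\eta$. By Lemma \ref{LemSuper} with $a=1$ and $\chi$ constant, only active frequencies occur in almost every $\phi$.

In the long-time mean of $\mu^e(t)$, the cross term between $\eta$ and $\eta'$ survives only if $\eta-\eta'\in\Lambda$ and $|\eta|=|\eta'|$. Split $\phi$ according to this equivalence relation. Consider one piece $\sum c_\eta e^{i\eta\cdot y}$. Let $\eta_0$ be one of its frequencies, and let $k\in\Z^d$ project to $\eta_0$. The piece contributes a multiple of $|f|^2dx\otimes\delta_\xi$, where $f$ is the normalization of
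\[
\sum c_\eta\, e^{i(k+\eta-\eta_0)\cdot(x-z)} .
\]
This defines a block. Since $\eta_0$ is active, $\lambda_n\in\{|k+w|^2:w\in L\}$ for infinitely many $n$. So its residue set contains $\bar\lambda$, and (\ref{QL}) follows.

For the converse, note that the set of quantum limits is weak-$*$ closed. We may thus assume that $M$ consists of finitely many blocks $(\Lambda_j,\xi_j,f_j)$, with weights $m_j$ and distinct $\xi_j$. Let $k_j'$ and $k_j''$ be the projections of $k_j$ on $E_{\Lambda_j}$ and $I_{\Lambda_j}$, and put
\[
F_j(w)=|k_j+w|^2=|k_j'|^2+|k_j''+w|^2,\qquad w\in L_j .
\]
For all but finitely many primes $\ell$, the form is unimodular and $F_j(L_j\otimes\Z_\ell)=\Z_\ell$. For every $\ell$ this image is open. Indeed, the gradient of $F_j$ vanishes only where $k_j''+w=0$. If that point lies in $L_j\otimes\Z_\ell$, its value is also taken at a point of nonzero gradient, because forms in five or more variables are isotropic over $\mathbb Q_\ell$.

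Hence all integers $\lambda$ in a suitable residue class containing $\bar\lambda$ are represented by every $F_j$ over every $\Z_\ell$. Clear the denominators of $k_j''$ and apply the approximation theorem. As $\lambda\to\infty$ in that class, we obtain $w_j\in L_j$ with $F_j(w_j)=\lambda$ and $w_j/\sqrt\lambda\to\xi_j$. Then $\sum_j\sqrt{m_j}\,e^{iw_j\cdot x}f_j$ is an eigenfunction with eigenvalue $\lambda$. For large $\lambda$ its terms have disjoint spectra, so it is normalized. Since the $\xi_j$ are distinct, its Wigner distribution tends to $\sum_jm_j|f_j|^2dx\otimes\delta_{\xi_j}$.
\end{proof}

We do not classify quantum limits containing blocks with $\dim I_\Lambda\le4$. For them, further Diophantine constraints can appear, as they already do in dimension two \cite{Jak}.

\section{Appendix: a product formula}

\begin{lemma}\label{LemProd}
Let $K(t)$ and $L(t)$, $|t|\le\tau$, be strongly measurable families of operators on a Hilbert space. Assume that $K(t)$ is self-adjoint, $\|K(t)\|\le c$, and $\|L(t)\|\le\rho(t)$ with $\rho$ integrable. Let $W$ solve $i\partial_tW=KW$, $W(0)=1$. Divide $[-\tau,\tau]$ into $2m$ equal intervals $J$. There is a noncommutative polynomial, depending only on $m$, whose value at the operators $\int_JK$ and $\int_JL$ differs in norm from $\int W^*LW\,dt$ by at most $C(c,\tau)\|\rho\|_{L^1}/m$.
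\end{lemma}

\begin{proof}
The operators $W(t)$ are unitary, and $\|W(t)-W(s)\|\le c|t-s|$. Let $t_J$ be an endpoint of $J$. The integral differs from
\[
\sum_JW(t_J)^*\Big(\int_JL\Big)W(t_J)
\]
by at most $2c\tau\|\rho\|_{L^1}/m$. By Duhamel's formula, the propagator across $J$, forward or backward, differs from $1\mp i\int_JK$ by at most $(c\tau/m)^2$. Telescoping shows that $W(t_J)$ is within $e^{c\tau}c^2\tau^2/m$ of an ordered product of such factors. Substitute these products and their adjoints in the sum.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AJM} T. A\"issiou, D. Jakobson, F. Maci\`a, Uniform estimates for the solutions of the Schr\"odinger equation on the torus and regularity of semiclassical measures, arXiv:1110.6521.

\bibitem{AFM} N. Anantharaman, C. Fermanian-Kammerer, F. Maci\`a, Semiclassical completely integrable systems: long-time dynamics and observability via two-microlocal Wigner measures, \emph{Amer. J. Math.} 137 (2015).

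\bibitem{AM} N. Anantharaman, F. Maci\`a, Semiclassical measures for the Schr\"odinger equation on the torus, \emph{J. Eur. Math. Soc.} 16 (2014).

\bibitem{BBZ} J. Bourgain, N. Burq, M. Zworski, Control for Schr\"odinger operators on 2-tori: rough potentials, \emph{J. Eur. Math. Soc.} 15 (2013).

\bibitem{Burq} N. Burq, Semi-classical measures for inhomogeneous Schr\"odinger equations on tori, arXiv:1209.3739.

\bibitem{BZ} N. Burq, H. Zhu, Observability of Schr\"odinger propagators on tori in rough settings, arXiv:2509.23965.

\bibitem{DFGGL} Y. Deng, C. Fan, S. Guo, Z. Guo, Y. Luo, Sharp Strichartz estimates on the one-dimensional torus, arXiv:2609.18670.

\bibitem{FK} C. Fermanian-Kammerer, Mesures semi-classiques 2-microlocales, \emph{C. R. Acad. Sci. Paris} 331 (2000).

\bibitem{Jak} D. Jakobson, Quantum limits on flat tori, \emph{Ann. of Math.} 145 (1997).

\bibitem{M} F. Maci\`a, High-frequency propagation for the Schr\"odinger equation on the torus, \emph{J. Funct. Anal.} 258 (2010); arXiv:0908.4512.

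\bibitem{Sar} N. T. Sardari, Optimal strong approximation for quadratic forms, \emph{Duke Math. J.} 168 (2019).

\bibitem{Wei} L. Wei, Sharp endpoint Strichartz estimates on the torus from a single subcritical estimate, arXiv:2612.43362.

\bibitem{Zyg} A. Zygmund, On Fourier coefficients and transforms of functions of two variables, \emph{Studia Math.} 50 (1974).

\bibitem{Y} Lossless global endpoint Strichartz estimates on waveguides via subcritical periodic Strichartz estimates, preprint, arXiv:2612.31158.

\bibitem{Dec} Lossless subcritical decoupling for positively curved hypersurfaces, preprint, arXiv:2612.48329.

\end{thebibliography}

\end{document}
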